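\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{theoi}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newenvironment{prf}{\noindent Proof:}{\hfill$\Box$\medskip}

\begin{document}

\title{Non-abelian Hodge cycles over the flex and Desboves loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $A$ be a compact Riemann surface, $K$ its canonical bundle and $P\subset A$ a finite set with $A-P$ hyperbolic. Put $x=(A,P)$ and $Q_x=H^0(A,K^2(P))$. The $SL_2$-local systems on $A-P$ with parabolic local monodromy have three moduli spaces, $M_B$, $M_{dR,x}$ and $M_{Dol,x}$; our conventions are fixed in section 1. These are three algebraic structures on one topological space, and we write $\Psi_x:M_{Dol,x}\to M_B$ for the non-abelian Hodge correspondence. A subvariety is seldom algebraic for all three. The familiar examples consist of local systems pulled back from an orbifold quotient of $A$, or induced from rank one.

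Lam \cite{La} has proposed two examples of another kind. Let $\F$ be either the flex locus in $\mathcal M_{1,3}$, found by McMullen, Mukamel and Wright \cite{MMW}, or the Desboves locus in $\mathcal M_{3,4}$, found in \cite{La}. Both are surfaces. A general $x\in\F$ comes with a map $\pi:A\to\PP^1$ such that $\pi^*\Oo(1)\simeq K^2(P)$, hence with a plane $W_x\subset Q_x$. For general $q\in W_x$, the form $\omega_q=\sqrt q$ on the spectral curve $X_q$ is supported on an abelian surface $B_q\subset \mathrm{Prym}(X_q/A)$, which varies algebraically \cite{MMW,La}. We identify the Hitchin fibre over $q$ with this Prym variety, taking the origin on the Hitchin section. The closure of the union of the $B_q$ is then an irreducible fourfold
$$\Hh_x\subset M_{Dol,x}.$$
At the remaining points of $\F$, we let $\Hh_x$ be the fibre of the closure of this family.

Lam conjectures \cite[Conjecture 1.10.1]{La} that $\Hh_x$ is also algebraic in the Betti and de Rham structures, and is preserved by monodromy and by isomonodromic deformation along $\F$. He shows that it is a $\C^*$-stable integrable subsystem, stable under the non-abelian Kodaira--Spencer map, and he gives numerical evidence. We prove the conjecture for both loci. Let $\T$ be Teichm\"uller space, $\T_\F\subset\T$ an irreducible component of the preimage of $\F$, and $\kappa$ a theta characteristic.

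\begin{theoi}\label{main}
There is an irreducible closed algebraic subvariety $Z\subset M_B$, of dimension four, with the following properties.
\begin{enumerate}
\item $\Psi_x(\Hh_x)=Z$ for every $x\in\T_\F$.
\item The connections with monodromy in $Z$ form an algebraic subvariety of the relative de Rham moduli space over a finite cover of $\F$. It is a union of isomonodromy leaves.
\item $Z$ is stable under the mapping classes which preserve $\T_\F$ and $\kappa$. Its image in the $PSL_2$-character variety is stable under the whole stabilizer of $\T_\F$.
\end{enumerate}
\end{theoi}

The proof identifies $Z$, and gives the consequences for hyperbolic geometry predicted in \cite{La}. We embed $\T$ in $M_B$ by uniformization.

\begin{theoi}\label{hyp}
$Z$ is the Zariski closure of $\T_\F$, and $Z\cap\T=\T_\F$. Thus $\T_\F$ is cut out of $\T$ by polynomial relations between traces. Moreover its second fundamental form for the Weil--Petersson metric vanishes. In particular, the Desboves locus is Weil--Petersson totally geodesic.
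\end{theoi}

In both cases $A$ is a plane curve, and we work on the surface of collinear triples $(a_1,a_2,a_3)$ of points of $A$. A local system $V$ on $A-P$ gives a local system $a_1^*V\otimes a_2^*V\otimes a_3^*V$ on an open part of a branched cover of this surface. We show that $Z$ is a component of a jump locus for its first cohomology. The main step is to construct one class, at the Fuchsian point, whose first order obstruction singles out $W_x$ in $Q_x$.

Several general ideas are borrowed. Jump loci were used to produce subvarieties algebraic in several structures by Simpson \cite{S2} and Arapura \cite{Ar}, and their study through cup products is due to Green and Lazarsfeld \cite{GL}. Proposition \ref{tangent} uses, to first order only, the Hodge structure on deformations of a variation of Hodge structure, as in \cite{GM,ES}. Tensor powers of a local system along a linear system occur in Drinfeld's work \cite{Dr}. From \cite{MMW,La} we use only the description of the two loci and the existence of $B_q$.

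Section 2 contains the projective geometry and section 3 constructs the class. The theorems are proved in section 4.

\section{Basic facts in non-abelian Hodge theory}

\subsection{The moduli spaces}

Put $L=\kappa(P/2)$. This is a square root of $K(P)$ on any cover where $P$ becomes an even divisor.

The space $M_{Dol,x}$ parametrizes polystable pairs $(E,\theta)$, where $E$ has rank two, $\det E=K(P)^{-1}$, and $\theta\in H^0(\mathrm{End}_0(E)\otimes K(P))$ has nilpotent residues. The space $M_B$ parametrizes semisimple $SL_2$-local systems on $A-P$ whose local monodromies have trace $-2$. The space $M_{dR,x}$ parametrizes their Deligne extensions, whose residues have the single eigenvalue $1/2$. It is analytically isomorphic to $M_B$.

The \emph{Hitchin section} is $s(q)=(\Oo\oplus K(P)^{-1},\theta_0+q)$, where $\theta_0$ maps the first summand identically to the second, and $q\in Q_x$ maps the second to the first. If the spectral curve $\sigma:X_q\to A$ is smooth, the Hitchin fibre over $q$ consists of the $\sigma_*\eta$ with $\eta\in\mathrm{Prym}(X_q/A)$, and $s(q)=\sigma_*\Oo$.

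\begin{theo}[\cite{S1,BBT,BAG}]\label{nah}
For $(E,\theta)\in M_{Dol,x}$, the bundle $E\otimes L$ on $A-P$ has a harmonic metric. Near a puncture $z=0$, it is comparable up to powers of $|\log|z||$ with the metric induced by smooth metrics on $E$ and $K(P)$. Taking monodromy gives a homeomorphism $\Psi_x:M_{Dol,x}\to M_B$. The map $\Psi_x\circ s$ is a homeomorphism of $Q_x$ onto $\T$, and it sends $0$ to the Fuchsian representation $\rho_x$.
\end{theo}

We also need continuity in $x$. The proof adapts that of \cite{S3}.

\begin{lem}\label{cont}
Let $x_j\to x$ in $\T$. If $(E_j,\theta_j)\in M_{Dol,x_j}$ tends to $(E,\theta)\in M_{Dol,x}$ in the relative moduli space, then $\Psi_{x_j}(E_j,\theta_j)\to\Psi_x(E,\theta)$.
\end{lem}

\begin{prf}
We may pass to subsequences. By the Kempf--Ness theorem, we may assume that the polystable pairs $(E_j,\theta_j)$ converge in the parameter scheme. Choose on them smooth metrics $k_j$ which converge, and let $h_j$ be the harmonic metrics. Identify the curves by diffeomorphisms which tend to the identity and are holomorphic near $P$.

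The differentials $\det\theta_j$ converge and have simple poles. So the eigenvalues of $\theta_j$ are uniformly bounded for the complete hyperbolic metrics. By Simpson's main estimate \cite{S1}, so is $|\theta_j|_{h_j}$. The equivariant harmonic maps are therefore uniformly Lipschitz. After conjugation they converge smoothly on compact sets, together with the monodromies. The limit is a harmonic bundle with bounded Higgs field. By \cite{S1} it comes from a point $(E',\theta')\in M_{Dol,x}$.

Let $g_j$ be the identity of $E_j\otimes L$, measured with $k_j$ at the source and $h_j$ at the target. Both metrics have uniformly bounded curvature. Hence, for some $c$ independent of $j$, the function $\log|g_j|-c\log|\log|z||$ is subharmonic on fixed discs around the punctures. It is $o(|\log|z||)$, so it is bounded by its boundary values. Rescale $g_j$ so that its maximum outside these discs is $1$. A subsequence converges to a nonzero morphism $(E,\theta)\to(E',\theta')$ on $A-P$. This morphism has logarithmic growth, so it extends across $P$.

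The two pairs are semistable, of rank two, with the same determinant. A nonzero morphism therefore forces them to have the same Jordan--H\"older factors.
\end{prf}

\subsection{Cohomology}

Let $\hat Y$ be smooth and projective, $D\subset \hat Y$ a simple normal crossings divisor, and $U=\hat Y-D$. Let $\V$ be a local system on $U$ with unipotent local monodromies. Assume that it has a tame harmonic metric with nilpotent residues and trivial filtrations. Write $(\E,\theta)$ for the canonical logarithmic Higgs bundle on $\hat Y$, and put
$$H^i(\E,\theta)=\mathbb H^i\big(\hat Y,(\E\otimes\Omega^\bullet(\log D),\theta\wedge)\big).$$

\begin{theo}[Mochizuki \cite{Mo}; see also \cite{BBT}]\label{comp}
$\dim H^i(U,\V)=\dim H^i(\E,\theta)$.
\end{theo}

The two spaces are the fibres at $1$ and at $0$ of the mixed twistor structure on cohomology.

\begin{theo}[Saito \cite{Sa}]\label{mhs}
If $\V$ is a polarized real variation of Hodge structure, then $H^i(U,\V)$ has a real mixed Hodge structure, compatible with pull-backs and cup products. Its Hodge filtration is induced by the logarithmic de Rham complex, and the associated graded space is $H^i(\E,\theta)$.
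\end{theo}

Finally we recall the Eichler--Shimura isomorphism (see \cite{Zu}). The tangent space of $M_B$ at $\rho_x$ is the parabolic cohomology of $\mathrm{ad}\,\rho_x$. It is the real Hodge structure
\begin{equation}\label{es}
T_{\rho_x}M_B=Q_x\oplus\overline{Q_x}
\end{equation}
of type $(2,-1),(-1,2)$. Its real part is $T_x\T$. The natural pairing of $q+\bar q\in T_x\T$ with a cotangent vector $q'\in Q_x$ is a fixed nonzero multiple of the Petersson product of $q'$ and $q$.

\section{Collinear triples}

In this section $x\in\F$ is general and $W=W_x$. On a subvariety of $A^3$, we write $a_i$ for the projections, $K_i=a_i^*K$ and $P_i=a_i^*P$. The pull-back of $q\in Q_x$ is a section $q(a_i)$ of $K_i^2(P_i)$. If $a_i$ lies in $P$ at a given point, $m_i$ denotes the pull-back of a local coordinate centred there. The letters $i,j,k$ always stand for a permutation of $1,2,3$.

\subsection{The common structure}

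The following statement is all that we shall use later.

\begin{prop}\label{geom}
There exist an irreducible normal surface $Y\subset A^3$, a Cartier divisor $C\subset Y$ with equation $y$, a line bundle $N$, sections $n_i\in H^0(Y,K_i\otimes N)$, and an element
$$\Phi\in W\otimes H^0(Y,\G),\qquad \G=N^2(C),$$
with the following properties.
\begin{enumerate}[\rm (Y1)]
\item $n_1+n_2+n_3=0$ as an $N$-valued form on the smooth locus of $Y$. Along $C$, the surface $Y$ is smooth and $(n_1,n_2,n_3)\neq0$.
\item $\Phi(a_i)=y\,n_i^2$, and $N^4(3C)\simeq\bigotimes_{i=1}^3K_i(P_i)$.
\item $C$ is a smooth curve in $A\times_{\PP^1}A\times_{\PP^1}A$. Any two points of a general fibre of $\pi$ are joined by a chain of triples in $C$. Each point of $C$ is of one of two kinds:
\begin{enumerate}[\rm (i)]
\item no $a_i$ is a critical point of $\pi$ or lies in $P$;
\item up to order, $a_1$ is not critical, and $a_2,a_3$ are simple critical points outside $P$.
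\end{enumerate}
\item $\Phi$ has finitely many zeros, none of them on $C$. At each zero $Y$ is smooth, with maximal ideal $\m$, and one of the following holds:
\begin{enumerate}[\rm (a)]
\item every $a_i$ lies in $P$, and no $n_i$ vanishes;
\item up to order, only $a_1$ lies in $P$, and $n_1\neq0$. The curve $m_1=0$ has a node, and $\m^2=(m_1,n_2^2,n_3^2)$.
\end{enumerate}
\end{enumerate}
\end{prop}

In both cases $Y$ will consist of collinear triples. We write $\Lambda$ for the line through the triple, and $H$ for the pull-back of the hyperplane class of the dual plane.

The smoothness in (Y3) will follow from the description of the points of $C$. At a point of kind (i), the fibre product is smooth. At a point of kind (ii), choose coordinates in which $\pi$ is $s_1$, $s_2^2$ and $s_3^2$ near $a_1$, $a_2$ and $a_3$. The fibre product has two smooth branches $s_3=\pm s_2$. Only one of them lies in $C$, because $a_1$ and $a_2$ will determine $a_3$.

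\subsection{The flex locus}

Here $A$ is a plane cubic and $P=A\cap\{\ell=0\}$ for a linear form $\ell$. The map $\pi$ is the projection from a point $o$ outside $A\cup\{\ell=0\}$. It is simply branched, and each point of $P$ is the non-critical point of a ramified fibre. If $\varpi\neq0$ is a holomorphic form on $A$, then $W$ consists of the $\ell'\varpi^2/\ell$ with $\ell'$ linear and $\ell'(o)=0$.

Let $Y$ be the abelian surface of triples which form a line section. View $\Lambda$ as a linear form with coefficients in $\Oo(H)$. Put $N=\Oo$, $n_i=a_i^*\varpi$ and
$$y=\Lambda(o),\qquad \Phi=\big(\Lambda(o)\,\ell-\ell(o)\,\Lambda\big)\,\varpi^2/\ell .$$

Property (Y1) is Abel's theorem. Since $\Lambda(a_i)=0$, we have $\Phi(a_i)=yn_i^2$. Also $P_1+P_2+P_3$ is the preimage of three lines of the dual plane, so it is equivalent to $3C$. This is (Y2). The curve $C$ is reduced and consists of the ordered fibres of $\pi$, which gives (Y3). Finally $\Phi$ vanishes only where $\Lambda$ is the line $\ell$. These zeros are of type (a), and they are not on $C$ since $\ell(o)\ne0$.

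\subsection{The Desboves locus}

Let $\Pi$ be the Hesse pencil, spanned by $G_0=x_0^3+x_1^3+x_2^3$ and $G_\infty=x_0x_1x_2$. The Desboves map is
$$\delta=\nabla G_0\times\nabla G_\infty=\big(x_0(x_1^3-x_2^3):x_1(x_2^3-x_0^3):x_2(x_0^3-x_1^3)\big).$$
It is multiplication by $-2$ on each smooth member of $\Pi$, with a flex as origin. It is undefined only at the vertices of the four triangles of $\Pi$. For a general linear form $\ell$, let $A$ be the smooth quartic with equation
$$F=\det(\ell,\nabla G_0,\nabla G_\infty).$$
We also write $\ell$ for the line that this form defines. The set $P=A\cap\ell$ consists of the four points where $\ell$ is tangent to a member of $\Pi$. The map $\pi$ is given by $\Pi$, and $W=\Pi/\ell$ under $K\simeq\Oo(1)$. The map $\delta$ extends to a morphism $A\to\ell$, and $\pi$ is its composite with the degree three map $\ell\to\PP^1$ given by $\Pi$. Hence
\begin{equation}\label{cube}
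\delta^*\Oo_\ell(3)\simeq K^3 .
\end{equation}

No point of $P$ is a flex of $A$. Indeed the pairs $(\ell,p)$ with $p\in P$ form an irreducible family, so one example suffices. Take $\ell=11x_0+2x_1-5x_2$ and $p=(1:2:3)$. Then $\ell\circ\delta$ has nonzero gradient at $p$, and its value at $(1,2+11s,3+26s)$ is $8892s^2+O(s^3)$.

\subsubsection{The surface}

Let $Y$ be the set of triples which form a line section together with a fourth point $a_4$. We extend the notation $K_i$ to $i=4$. The map $\Lambda$ from $Y$ to the dual plane is finite of degree $24$. The surface $Y$ is irreducible, because line sections have monodromy $S_4$.

We now view $\Lambda$ as a rank two subbundle of $\Oo_Y^3$, of determinant $\Oo(-H)$. The linear form $\lambda$ on $\Lambda$ which vanishes at $a_4$ is a section of $\Lambda^*\otimes N$, where $N=K_4(-H)$. Put $n_i=\lambda(a_i)$. It vanishes exactly where $a_i=a_4$. Abel's theorem, applied to a holomorphic form vanishing at $a_4$, gives $n_1+n_2+n_3=0$.

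Where $n_i\neq0$, the point $a_i$ is a simple root of the quadratic residual to $a_j+a_k$. So $Y$ is locally a graph, and is smooth. Thus $Y$ is a divisor in $A^3$ with isolated singularities, and it is normal.

Write $F|_\Lambda=\lambda F'$. Factoring $F|_\Lambda$ completely gives
\begin{equation}\label{four}
K_1\otimes K_2\otimes K_3\otimes K_4\simeq\Oo(4H).
\end{equation}
Let $Y_i$ be the numerical class of a fibre of $a_i$, for $1\le i\le4$. Then $H^2=24$ and $H\cdot Y_i=6$, and two distinct classes $Y_i$ have intersection number $2$.

\subsubsection{The curve}

Let $C_0\subset Y$ be the closure of the set of triples which are the intersection of a line with a smooth member of $\Pi$. The images under $\delta$ of such a triple are the three points where $\ell$ meets that member.

\begin{lem}\label{curve}
$C_0$ satisfies {\rm (Y3)}, and $C_0\cdot Y_i=8$ for $i\le3$.
\end{lem}

\begin{prf}
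On a smooth member $G$, the fibre of $\pi$ is $[-2]^{-1}(\ell\cap G)$. Suppose first that $\ell$ is transverse to $G$. The fibre then has twelve points, none in $P$, in three groups of four. Two points in different groups lie in exactly one triple. This gives the number $8$ and the assertion on chains. All triples over $G$ are of kind (i).

Suppose next that $\ell\cap G=2p+p'$, with $p\in P$. The four points over $p$ are simple critical points. The four points over $p'$ are not critical, and $p$ is one of them. All triples over $G$ are of kind (ii).

The four triangles are permuted by the symmetries of $\Pi$, so it remains to treat $G_\infty$. For $\ell=c_0x_0+c_1x_1+c_2x_2$, the restriction of $F$ to $x_2=0$ is proportional to $x_0x_1(c_0x_1^2-c_1x_0^2)$. So $A$ meets each side transversally, at two vertices and at two other points with the same image under $\delta$. The vertices are simple critical points of $\pi$, and the other points are not critical.

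A triple of $C_0$ over $G_\infty$ has three distinct images under $\delta$. If it contains no vertex, it is of kind (i). If it contains a vertex, its line meets the triangle with multiplicity at least four, so this line is a side. The triple then consists of two vertices and one other point, and is of kind (ii).
\end{prf}

In particular the three points of a triple of $C_0$ are never all equal, which gives the second half of (Y1) for $C_0$.

\subsubsection{Two apolarity relations}

We identify a cubic with a symmetric trilinear form. For a basis $a,b$ of $\Lambda$, let $g_0,\dots,g_3$ be $G(a,a,a)$, $G(a,a,b)$, $G(a,b,b)$, $G(b,b,b)$. Binary cubics carry the symplectic form
$$\langle G,G'\rangle=g_0g'_3-3g_1g'_2+3g_2g'_1-g_3g'_0 .$$
On $S^3\Lambda^*$ it takes values in $\Oo(3H)$.

\begin{lem}\label{apolar}
On every line, $\langle G,G'\rangle=0$ for all $G,G'\in\Pi$. If $G\in\Pi$ and $G(a_4,a_4,\cdot)=\ell$, then $\langle G,F'\rangle=0$.
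\end{lem}

\begin{prf}
Up to a constant, $\langle x_i^3,G_\infty\rangle$ is the value of $G_\infty$ at the point $x_i=0$ of the line. This value is zero, which proves the first assertion.

Take $a=a_4$ and complete $G$ to a basis $G,G'$ of $\Pi$. Put $p_0=G(a,a,\cdot)$, $p_1=G(a,b,\cdot)$ and $p_2=G(b,b,\cdot)$, and define $p'_0,p'_1,p'_2$ likewise. Differentiating the identity $\langle G,G'\rangle=0$ in $b$ and in $a$ gives
\begin{align*}
g_0p_2'-2g_1p_1'+g_2p_0'&=g_2'p_0-2g_1'p_1+g_0'p_2,\\
g_1p_2'-2g_2p_1'+g_3p_0'&=g_3'p_0-2g_2'p_1+g_1'p_2 .
\end{align*}
Since $\ell=p_0$, we have, up to a constant,
$$F'(a+sb)=\det(p_0,\,2p_1+sp_2,\,p_0'+2sp_1'+s^2p_2').$$
Expanding in $s$, we find that $\langle G,F'\rangle$ equals
$$\det(p_0,p_2,\,g_0p_2'-2g_1p_1'+g_2p_0')-2\det(p_0,p_1,\,g_1p_2'-2g_2p_1'+g_3p_0').$$
By the two identities this is $-2g_1'\det(p_0,p_2,p_1)-2g_1'\det(p_0,p_1,p_2)=0$.
\end{prf}

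\subsubsection{The sections $y$ and $\Phi$}

For $a\in A$, consider the map $G\mapsto G(a,a,\cdot)|_\ell$ from $\Pi$ to the linear forms on $\ell$. Its determinant is $F(a)$, and $A$ is smooth, so its rank is exactly one. Its image consists of the forms vanishing at $\delta(a)$. We thus get a surjection
$$\varphi:\Pi\otimes\Oo_A\to\mathcal Q=K^2\otimes\delta^*\Oo_\ell(-1),$$
and $\mathcal Q^3\simeq K^3$ by (\ref{cube}). Pull $\varphi$ back by $a_4$.

By Lemma \ref{apolar} and continuity, $\langle\cdot,F'\rangle$ vanishes on $\ker\varphi$. So does $\langle\cdot,\ell\lambda^2\rangle$, since $\langle G,\ell\lambda^2\rangle$ is a constant multiple of $G(a_4,a_4,b)$, where $b$ is the point $\Lambda\cap\ell$. Define $y$ and $y'$ by
$$\langle G,F'\rangle=y\,\varphi(G),\qquad\langle G,\ell\lambda^2\rangle=y'\varphi(G)\qquad(G\in\Pi).$$
Then $y$ is a section of $\Oo(3H)\otimes N^{-1}\otimes a_4^*\mathcal Q^{-1}$.

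Unless $\Lambda$ is a side of a triangle, $\Pi|_\Lambda$ is a Lagrangian plane. So $y$ vanishes at such a point exactly when $F'\in\Pi|_\Lambda$. In particular $y$ is not identically zero, and it vanishes on $C_0$.

Let $C$ be its divisor. Numerically $C=4H-8Y_4$, so $C\cdot Y_i=8$ for $i\le3$. The effective divisor $C-C_0$ therefore has degree zero for the ample class $Y_1+Y_2+Y_3$. Hence $C=C_0$. By (\ref{four}),
$$N^4(3C)\simeq\Oo(8H)\otimes K_4^{-2}\simeq(K_1\otimes K_2\otimes K_3)^2\simeq\textstyle\bigotimes_{i=1}^3K_i(P_i).$$

The binary cubic $y\ell\lambda^2-y'F'$ is orthogonal to $\Pi|_\Lambda$. Outside a finite subset of $Y$ it is therefore the restriction of a unique $\tilde\Phi\in\Pi\otimes N^2(C)$, and $\tilde\Phi$ extends to $Y$ by normality. Put $\Phi=\tilde\Phi/\ell$. Since $F'(a_i)=0$, we get $\Phi(a_i)=yn_i^2$. We have proved (Y1), (Y2) and (Y3).

\subsubsection{The zeros of $\Phi$}

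Suppose that $\Phi$ vanishes on a component of $C$. Then $y'$ vanishes there too, so $\Lambda$ contains $\delta(a_4)$ along this component. As $\Lambda$ is not constant, neither is $a_4$. So $a_4$ takes a value $p\in P$. At such a point $\Lambda$ contains the two distinct points $p$ and $\delta(p)$ of $\ell$. Hence $\Lambda=\ell$ and all $a_i$ lie in $P$, which contradicts (Y3).

On $C$ we have $\Phi(a_1)=0$. So $\Phi|_C$ is a section of $\G\otimes K_1^2(P_1)^{-1}$, and it is nonzero on every component. Numerically $\G=2H$, so this line bundle has degree
$$2H\cdot C-12\,Y_1\cdot C=96-96=0.$$
Thus $\Phi$ has no zero on $C$.

At a zero of $\Phi$ we now have $y\ell\lambda^2=y'F'$ with $y\ne0$. One possibility is $\Lambda=\ell$, which gives type (a). Otherwise $\Lambda\cdot A=p+3a_4$ with $p\in P$, and $a_4\notin P$. There are finitely many such points.

At such a point, say $a_1=p$. Then $n_1\neq0$. Let $s_2,s_3,s_4$ be the pull-backs of a coordinate centred at the flex $a_4$. The functions $s_2,s_3$ are coordinates on $Y$. The group $S_3$ permuting $a_2,a_3,a_4$ acts on $\m/\m^2$ by a two-dimensional quotient of the permutation representation. So $s_2+s_3+s_4\in\m^2$.

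Up to a common constant, the linear parts of $n_2$ and $n_3$ are therefore $2s_2+s_3$ and $s_2+2s_3$. By (Y1), the function $m_1$ begins with a nonzero multiple of $s_2^2+s_2s_3+s_3^2$. This quadratic form is nondegenerate, and it is independent of $(2s_2+s_3)^2$ and $(s_2+2s_3)^2$. The zero is of type (b). This completes the proof of Proposition \ref{geom}.

\section{A cohomology class at the Fuchsian point}

\subsection{The Higgs complex}

Choose a rational function on $A$ with simple zeros along $P$, and adjoin to $\C(Y)$ square roots of its three pull-backs. The divisors $P_i$ become even, so the $L_i=a_i^*L$ become line bundles. By (Y2), the bundle
$$R=L_1\otimes L_2\otimes L_3\otimes\G^{-1}$$
is a square root of $\Oo(C)$. Adjoin also a section $t$ of $R$ with $t^2=y$.

Let $\hat Y$ be a smooth projective model of the resulting field. We choose it to dominate the blow-up of $Y$ at the zeros of $\Phi$, and so that the reduced preimage $D$ of $P_1+P_2+P_3$ has simple normal crossings. Over a general point of $C$, the map $\hat Y\to Y$ is locally $(t,w)\mapsto(y,w)=(t^2,w)$. Put $U=\hat Y-D$.

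To $V\in M_B$ we attach the local system $\V=\bigotimes a_i^*V$ on $U$. It has unipotent local monodromies. If $V=\Psi_x(E,\theta)$, the Higgs bundle of $\V$ is $\E=\bigotimes(a_i^*E\otimes L_i)$, with the sum of the three Higgs fields.

For the rest of this section $V=\rho_x$. Then $\E=\bigotimes(L_i\oplus L_i^{-1})=\E_0\oplus\dots\oplus\E_3$, graded by the number of positive exponents, and $\E_0=R^{-1}\otimes\G^{-1}$. We have $\E_r=\K_r\otimes\E_0$, where
$$\K_1=\textstyle\bigoplus_iK_i(P_i),\qquad\K_2=\bigoplus_iK_j(P_j)\otimes K_k(P_k)$$
are already defined on $Y$.

Let $\xi_i$ be the pull-back of a local generator of $K(P)$. It is a logarithmic form, and we take $\xi_i=dm_i/m_i$ near a point where $a_i\in P$. These generators give frames $(e_i)$ of $\K_1$ and $(\epsilon_i)$ of $\K_2$. Write $q(a_i)=\hat q_i\xi_i^2$ and $n_i=\hat n_i\xi_i$. The Higgs field $\theta:\K_2\to\K_1\otimes\Omega^1(\log)$ is
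$$\theta\Big(\sum f_i\epsilon_i\Big)=\sum_i(f_j\xi_k+f_k\xi_j)\,e_i .$$
It is injective, since its value on a general tangent vector is a matrix of determinant $2\xi_1\xi_2\xi_3$.

An element $q\in Q_x$ deforms $\theta$. It acts on $\E_0$ through the $\K_1$-valued form
$$[q]=\sum_i\hat q_i\xi_i\,e_i .$$
This form is holomorphic on $Y$, because $q$ has only simple poles, and $\theta\wedge[q]=0$. Properties (Y1) and (Y2) give the basic identity
\begin{equation}\label{basic}
[\Phi]=-\theta(f_\Phi),\qquad f_\Phi=y\sum_i\hat n_j\hat n_k\,\epsilon_i .
\end{equation}

Fix a volume form on $W$. Away from the zeros of $\Phi$, choose locally $\Phi'\in W\otimes\G^{-1}$ with $\Phi\wedge\Phi'=1$. By (\ref{basic}), the form $[\Phi']$ is independent of this choice modulo $\theta(\K_2\otimes\G^{-1})$.

Call \emph{representative} a local meromorphic section $\beta$ of $\K_1\otimes\Omega^1_Y\otimes\G^{-1}$ which, away from the zeros of $\Phi$, is locally of the form $[\Phi']-\theta(f)$ with $f$ holomorphic. Call it \emph{good} if $t^{-1}\beta$ is a holomorphic section of $\E_1\otimes\Omega^1(\log D)$ on $\hat Y$.

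\subsection{Local representatives}

\begin{prop}\label{local}
Every point of $Y$ has a neighbourhood with a good representative.
\end{prop}

\begin{prf}
Away from $C$ and from the zeros of $\Phi$, the form $[\Phi']$ is good.

\emph{Step 1: coordinates along $C$.} Fix a point of $C$. Let $z$ be a coordinate on $\PP^1$ centred at its image, and put $z_i=z\circ\pi\circ a_i$. Choose $u\in W$ which does not vanish on this fibre, as a section of $K^2(P)$. Then $u$ and $zu$ form a basis of $W$.

At our point $\Phi\neq0$ and $\Phi(a_i)=0$. So we can trivialize $\G$ in such a way that $\Phi=(z-\tau)u$ for a function $\tau$ on $Y$. Up to a constant we may take $\Phi'=u$. If $a_i\notin P$, then $\hat u_i$ is a unit and (Y2) reads
\begin{equation}\label{nu}
z_i-\tau=y\,\nu_i,\qquad\nu_i=\hat n_i^2/\hat u_i .
\end{equation}

Complete $y$ to coordinates $(y,w)$, and put $l_i=\xi_i(\partial_w)$. Suppose that no $a_i$ lies in $P$. Since $t^{-1}dy=2\,dt$, the form $[u]-\theta(f)$ is good as soon as its coefficient of $dw$ vanishes on $C$. This means $f_jl_k+f_kl_j=\hat u_il_i$ on $C$. The solution is
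\begin{equation}\label{sol}
f_i=\frac{\gamma_j+\gamma_k-\gamma_i}{2\,l_jl_k},\qquad\gamma_i=\hat u_il_i^2 .
\end{equation}
At a point of kind (i) the $l_i$ are units, and we are done.

\emph{Step 2: points of kind} (ii). Here $z_2=s_2^2$ and $z_3=s_3^2$. The functions $l_2,l_3$ are units, and $a_1|_C$ is ramified with index two. By (\ref{nu}),
$$s_2^2-s_3^2=y(\nu_2-\nu_3).$$
Since $y\notin\m^2$, we have $\nu_2=\nu_3$ at our point. If this common value were zero, $n_2$ and $n_3$ would vanish, so $n_1$ would not. Then $s_2,s_3$ would be coordinates on $Y$, while $s_2^2-s_3^2\in\m^3$. This is absurd, so $n_2$ and $n_3$ are both nonzero.

Evaluating (Y1) on $\partial_w$ gives $\hat n_2l_2=-\hat n_3l_3$ at our point. Squaring and dividing by $\nu_2=\nu_3$, we get $\gamma_2=\gamma_3$ there.

Suppose $a_1\notin P$. Then $l_1|_C$ has a simple zero, and the numerators of $f_2$ and $f_3$ in (\ref{sol}) vanish. So (\ref{sol}) is holomorphic on $C$, and we are done.

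\emph{Step 3: points of kind} (ii) \emph{with $a_1\in P$.} Since $n_2\neq0$, the form $dm_1$ does not vanish on $Y$. The function $m_1|_C$ has a double zero. So we can choose $w$ and the local equation $y$ such that $m_1=y+w^2$. Put $\psi=w\xi_1-2\,dw$. On $\hat Y$ we have
$$t^{-1}\psi=\frac{2(w\,dt-t\,dw)}{w^2+t^2}=\frac1{\sqrt{-1}}\;d\log\frac{w+\sqrt{-1}\,t}{w-\sqrt{-1}\,t},$$
which is logarithmic along $D$. It is therefore enough to arrange that $[u]-\theta(f)$ lies in the module generated by $dy$ and $\psi$.

Write $\hat u_1=m_1u_1$ and look for $f=(f_1,wg_2,wg_3)$. Modulo $dy$ and $\psi$ we have $\hat u_1\xi_1\equiv2wu_1\,dw$ and $w\xi_1\equiv2\,dw$. So it suffices to solve
$$g_2l_3+g_3l_2=2u_1,\qquad f_1l_3+2g_3=\hat u_2l_2,\qquad f_1l_2+2g_2=\hat u_3l_3 .$$
The determinant of this system is the unit $4l_2l_3$.

\emph{Step 4: zeros of $\Phi$.} Here $y$ is a unit. Write $\Phi=\phi_0q_0+\phi_1q_1$ in a unimodular basis of $W$, and put $I=(\phi_0,\phi_1)$. By (Y2), the ideal $I$ contains $m_in_i^2$ if $a_i\in P$, and $n_i^2$ otherwise.

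In type (a), any two of the $m_i$ are coordinates, so $I=\m$. All coefficients of $f_\Phi$ lie in $\m^2=\m I$.

In type (b), we have $I\supset\m^2$. As $\m^2$ needs three generators, $I\not\subset\m^2$. The coefficient of $\epsilon_1$ in $f_\Phi$ lies in $\m^2\subset I$. The other two lie in $\m^3\subset\m I$.

In both types we may assume $\phi_0\notin\m^2$. We can also write $f_\Phi=\phi_0f^0+\phi_1f^1$, where the coefficient of $\epsilon_i$ in $f^0$ and $f^1$ lies in $\m$ whenever $\xi_j$ or $\xi_k$ has a pole. By (\ref{basic}),
$$\beta=\frac{[q_1]+\theta(f^1)}{\phi_0}=-\frac{[q_0]+\theta(f^0)}{\phi_1}$$
is a representative.

Blow up the point. The preimage of $P_1+P_2+P_3$ then has normal crossings, and $\beta$ is logarithmic away from the exceptional curve. The numerator $[q_1]+\theta(f^1)$ is a sum of holomorphic forms and of logarithmic forms with coefficients in $\m$. So it vanishes along the exceptional curve as a logarithmic form. As $\phi_0$ vanishes there to order one, $\beta$ is logarithmic in codimension one, hence everywhere. It remains logarithmic on $\hat Y$.
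\end{prf}

\subsection{The class and its obstruction}

Two good representatives differ by $\theta(f)$ for a unique $f$. This $f$ is holomorphic outside a finite set, hence everywhere, as $Y$ is normal. At a general point of $C$, the coefficient of $dw$ in $\theta(f)$ vanishes on $C$, and the $l_i$ are units. So $f$ vanishes on $C$, and $t^{-1}f$ is holomorphic on $\hat Y$.

The forms $t^{-1}\beta$ and the sections $t^{-1}f$ therefore make up a \v Cech cocycle of the Higgs complex. We denote its class by
$$\alpha\in H^1(\E,\theta).$$
Each $q\in Q_x$ defines a map $q\wedge:H^1(\E,\theta)\to H^2(\E,\theta)$. Put
$$Q_\alpha=\{q\in Q_x:\ q\wedge\alpha=0\}.$$

\begin{prop}\label{obs}
If $\dim Q_\alpha\ge2$, then $Q_\alpha=W$.
\end{prop}

\begin{prf}
Work at a general point of any component of $C$, with $\xi_i=dz_i$ and $w=\tau$. By (\ref{nu}), we have $\xi_i=dw+\nu_i\,dy$ along $C$. For a good representative $[u]-\theta(f)$, we have $f_j+f_k=\hat u_i$ on $C$. Along $t=0$ the class $\alpha$ is then represented by $2\sum v_ie_i\,dt$, where
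$$v_i=\hat u_i\nu_i-f_j\nu_k-f_k\nu_j=f_kd_k-f_jd_j,\qquad d_i=\nu_j-\nu_k,$$
and $(i,j,k)$ is cyclic. Note that $\sum v_i=\sum d_i=0$.

We claim that $v\ne0$. We have $d\neq0$, because $Y$ is immersed in $A^3$. The covector $\hat n$ is proportional to $d$, since both annihilate $(1,1,1)$ and $\nu$. If $v=0$, then $f_id_i=c$ is independent of $i$.

If $c=0$, two of the $f_i$ vanish. Then some $\hat u_i$ vanishes, which is false. If $c\neq0$, then $\hat u_i=-c\,d_i^2/(d_1d_2d_3)$. So $\nu_i=\hat n_i^2/\hat u_i$ is independent of $i$ and $d=0$, which is false too. This proves the claim.

Let $q\in Q_\alpha$ be nonzero. Locally, $q\wedge\alpha$ is the product of $\theta$ with a form with values in $\E_3$. Compare the coefficients of $dt\wedge dw$ along $t=0$, where $\xi_i=dw$. We find that
\begin{equation}\label{ratio}
v_2\hat q_3+v_3\hat q_2=v_3\hat q_1+v_1\hat q_3=v_1\hat q_2+v_2\hat q_1 .
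\end{equation}
If $v_1=0$, then $v_2=-v_3\ne0$ and (\ref{ratio}) gives $\hat q_1=0$. This is impossible at a general point. By symmetry, no $v_i$ vanishes. The three linear forms in (\ref{ratio}) have determinant $2v_1v_2v_3$, so (\ref{ratio}) determines $(\hat q_1:\hat q_2:\hat q_3)$.

Now let $q,q'\in Q_\alpha$ be independent. We have shown that $q/q'$ takes the same value at the three points of a general triple of $C$. By (Y3), it factors through $\pi$. But it is a ratio of two sections of $K^2(P)$, so its degree is at most $\deg K^2(P)=\deg\pi$. Hence the divisors of these two sections are fibres of $\pi$, and $q,q'\in W$.
\end{prf}

\section{Proof of Theorems \ref{main} and \ref{hyp}}

\subsection{The jump locus}

Choose an irreducible normal variety $S$, finite and surjective over $\F$, which carries a family of triples $(A,P,\kappa)$. Its universal cover $\tilde S$ maps onto $\T_\F$.

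We perform the preceding constructions over an algebraic closure of $\C(S)$, and then replace $S$ by a finite cover. We obtain a smooth dense open subset $S^\circ$, \'etale over $\F$, over which the $\hat Y$ form a smooth projective family with a relative normal crossings divisor $D$. The preimage $\tilde S^\circ$ of $S^\circ$ in $\tilde S$ is connected. Over it, the surface $U$ and the maps $\pi_1(U)\to\pi_1(A-P)$ are locally constant. So the function
$$h(V)=\dim H^1(U,\V)$$
on $M_B$ does not depend on $x\in\tilde S^\circ$.

Let $h_0$ be the minimum of $h(\rho_x)$ for $x\in\tilde S^\circ$, and put
$$\Sigma=\{V\in M_B:\ h(V)\ge h_0\}.$$
By semicontinuity on the representation scheme, $\Sigma$ is Zariski closed. It contains $\T_\F$. Call $x\in\tilde S^\circ$ \emph{generic} if $h(\rho_x)=h_0$. The generic points form the complement of a proper real analytic subset, so they are open and dense.

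We shall use the following standard fact \cite{GL}. Consider a family of complexes with a point where $\dim H^1=h_0$. If a direction is tangent there to the locus $\dim H^1\ge h_0$, then the derivative of the family in that direction induces zero from $H^1$ to $H^2$. Indeed, in a minimal complex at that point, the differential from degree one to degree two vanishes along the locus.

\begin{prop}\label{tangent}
Let $x$ be generic. Then $Q_\alpha=W_x$, and $\Sigma$ is smooth at $\rho_x$, with tangent space $W_x\oplus\overline{W_x}$.
\end{prop}

\begin{prf}
Let $T\subset T_{\rho_x}M_B$ be the set of classes whose cup product $H^1(U,\V)\to H^2(U,\V)$ vanishes. It contains the Zariski tangent space of $\Sigma$. By Theorem \ref{mhs}, it is a real sub-Hodge structure of (\ref{es}). So $T=Q'\oplus\overline{Q'}$ for a subspace $Q'\subset Q_x$.

An element $q\in Q'$ shifts the Hodge filtration by two, and it induces $q\wedge$ on the graded spaces. Hence $Q'\subset Q_\alpha$.

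On the other hand $\Sigma$ contains $\T_\F$, which near $\rho_x$ is a totally real analytic submanifold of real dimension four. Therefore
$$4\le\dim_{\rho_x}\Sigma\le\dim T_{\rho_x}\Sigma\le2\dim Q'\le2\dim Q_\alpha .$$
By Proposition \ref{obs} we have $Q_\alpha=W_x$, and all these inequalities are equalities.
\end{prf}

Let $Z$ be the Zariski closure of $\T_\F$. It is irreducible, since $\T_\F$ has a dense connected real analytic open part. By Proposition \ref{tangent}, it has dimension four and is the only component of $\Sigma$ through $\rho_x$, for every generic $x$.

Assertion (3) of Theorem \ref{main} follows. A mapping class which preserves $\T_\F$ preserves its closure $Z$, up to the sign character by which it changes $\kappa$.

\subsection{The Dolbeault side}

Fix a generic $x$, and put $\Sigma_x=\Psi_x^{-1}(\Sigma)$. By Theorem \ref{comp}, this is the locus where $\dim H^1(\E,\theta)\ge h_0$. So it is Zariski closed in $M_{Dol,x}$, and stable under $\C^*$.

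\begin{lem}\label{section}
$s^{-1}(\Sigma_x)=W_x$ and $\Sigma\cap\T=\T_\F$.
\end{lem}

\begin{prf}
The set $s^{-1}(\Sigma_x)$ is an algebraic cone in $Q_x$. If it contains $q$, it contains the line through $q$, so $q\wedge$ vanishes on $H^1(\E,\theta)$. Hence the cone lies in $Q_\alpha=W_x$. By Theorem \ref{nah} it contains a homeomorphic copy of $\T_\F$, which has real dimension four. So it equals $W_x$.

Thus $\Sigma\cap\T$ is homeomorphic to $\mathbb R^4$, and $\T_\F$ is closed in it. The smooth locus of $\T_\F$ is open in it, by invariance of domain. The singular locus has real dimension at most two and does not separate. So $\T_\F$ is the whole of $\Sigma\cap\T$.
\end{prf}

\begin{lem}\label{fibres}
$\Hh_x\subset\Sigma_x$.
\end{lem}

\begin{prf}
Let $H_q\subset H^1(X_q,\Q)$ be the four-dimensional subspace which defines $B_q\subset\mathrm{Pic}^0(X_q)$. Its complexification contains the class of $\omega_q$.

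The derivatives of this class along $W_x$ are the classes of the holomorphic forms $q'/2\omega_q$, with $q'\in W_x$. They span a plane of type $(1,0)$. So a flat rational subspace whose complexification contains $\omega_q$ for an open set of $q$ has dimension at least four. Hence, for very general $q\in W_x$, no proper rational subspace of $H_q$ contains $\omega_q$ in its complexification.

Since $\Sigma_x$ is closed, it suffices to treat such a $q$. By Lemma \ref{section}, we need only show that $\dim H^1(\E,\theta)$ takes the same value at $\sigma_*\eta$, for $\eta\in B_q$, as at $\sigma_*\Oo$.

Let $\tilde Y=\hat Y\times_{A^3}X_q^3$, which is finite over $\hat Y$. The Higgs complex of $\sigma_*\eta$ is the direct image of a Koszul complex on $\tilde Y$, tensored with the pull-back of $\eta^{\boxtimes3}$. The differential is the product with $\omega=\omega_1+\omega_2+\omega_3$, the sum of the three tautological forms, viewed as a section of the pull-back of $\Omega^1(\log D)$. This complex is exact outside the zero set $\Gamma$ of $\omega$. It therefore suffices to trivialize $\eta^{\boxtimes3}$ on a neighbourhood of $\Gamma$.

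We claim that the holomorphic form $\sum\mathrm{pr}_i^*\omega_q$ of $X_q^3$ pulls back to zero on each component of $\Gamma$. This is clear for a component which does not lie over $D$. Consider a curve in $\Gamma$ over a component $D_0$ of $D$. If $a_i(D_0)\subset P$, then $\mathrm{pr}_i$ is constant on the curve, and $\omega_i$ vanishes on it as a section of $K_i(P_i)$. The other $\omega_i$ are generically regular forms. Their sum vanishes in $\Omega^1(\log D)$ along the curve, so it vanishes on its tangent vectors. This proves the claim.

Let $\gamma$ be a loop in $\Gamma$, and let $\bar\gamma\in H_1(X_q,\mathbb Z)$ be the sum of its three projections. By the claim, $\int_{\bar\gamma}\omega_q=0$. By the choice of $q$, all of $H_q$ vanishes on $\bar\gamma$. So the flat unitary connection of any $\eta\in B_q$ has trivial holonomy along $\bar\gamma$. The flat bundle $\eta^{\boxtimes3}$ is thus trivial on $\Gamma$, and on a neighbourhood which retracts onto $\Gamma$.
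\end{prf}

The irreducible components of a complex variety are determined by its topology. They are the closures of the connected components of the set of points where it is a topological manifold. Indeed it is not a manifold where two branches meet, since a subset of real codimension two cannot separate a manifold.

By Proposition \ref{tangent}, the variety $\Sigma_x$ has dimension four at $s(0)$. The fourfold $\Hh_x$ contains $s(0)$, so it is a component of $\Sigma_x$. Its image is a component of $\Sigma$ through $\rho_x$. Hence
$$\Psi_x(\Hh_x)=Z\quad\text{for generic }x .$$

Now let $x$ be any point of $\tilde S$. The family of the $\Hh_x$ comes from an irreducible variety of dimension six over $S$, and the points lying over generic $x$ are dense in it. Lemma \ref{cont} therefore gives $\Psi_x(\Hh_x)\subset Z$.

The fibre $\Hh_x$ contains $s(0)$, and each of its components has dimension at least four. The map $\Psi_x$ embeds such a component as a closed subset of the irreducible fourfold $Z$, so its dimension is four. By invariance of domain and the separation argument of Lemma \ref{section}, its image is all of $Z$. This proves assertion (1) of Theorem \ref{main}.

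\subsection{The de Rham side}

By Deligne's comparison theorem \cite{De}, the number $h(V)$ is the dimension of the first hypercohomology of the logarithmic de Rham complex on $\hat Y$. By semicontinuity, the condition $h\ge h_0$ defines a Zariski closed subset of the relative de Rham moduli space over $S^\circ$.

Locally over $S^\circ$, this subset is analytically the product of the base with $\Sigma$. The component $Z$ is invariant under monodromy, so its copies form a union of irreducible components of this subset. They therefore form an algebraic subvariety. Its closure over $S$ is algebraic, and consists of all connections with monodromy in $Z$. It is a union of isomonodromy leaves by definition. This proves assertion (2), and completes the proof of Theorem \ref{main}.

\subsection{The Weil--Petersson metric}

The first assertions of Theorem \ref{hyp} follow from the definition of $Z$ and from Lemma \ref{section}.

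Let $x$ be generic. By Proposition \ref{tangent}, the tangent space of $\T_\F$ at $x$ consists of the $q+\bar q$ with $q\in W_x$. By the description of the pairing after (\ref{es}), the conormal space of $\T_\F$ is the Petersson orthogonal of $W_x$ in $Q_x$.

On the open set of generic points, the cotangent bundle of $\T$ is thus the orthogonal sum of two holomorphic subbundles: the conormal bundle, and the bundle of the $W_x$. The Chern connection preserves such a decomposition. The Weil--Petersson metric is K\"ahler, so its Chern connection is its Levi-Civita connection. The second fundamental form of $\T_\F$ therefore vanishes at generic points, and by continuity on the whole smooth locus. This completes the proof of Theorem \ref{hyp}.

\end{document}
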